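\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\x}{\mathbf x}
\newcommand{\T}{\mathsf T}
\newcommand{\vv}{\mathsf v}
\newcommand{\Var}{\operatorname{Var}}
\allowdisplaybreaks

\begin{document}

\title{Tracy--Widom fluctuations for ballistic RWRE in a static planar environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random walk in a static, i.i.d., uniformly elliptic environment on $\Z^2$ under condition $(T)$, at any strength of disorder. We compare the quenched and annealed probabilities that the walk reaches a line at distance $N$ at least $x$ above its typical height. For $N^{3/4-\epsilon}\le x\le N^{3/4+\epsilon}$, we couple their ratio to the stochastic heat equation with vanishing relative error. The ratio tends to one if $x\ll N^{3/4}$. Its logarithm converges to the KPZ equation if $x\asymp N^{3/4}$, and has GUE Tracy--Widom and Airy$_2$ fluctuations if $x\gg N^{3/4}$. The strength of the noise is determined by the quenched mean, for which we prove a central limit theorem on the scale $N^{1/4}$. The noise vanishes only if all local drifts are parallel to the velocity.
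\newline
MSC 2020 \emph{subject classifications.} 60K37, 60F10, 60H15, 82D30.
\end{abstract}

\section{Introduction}
\subsection{Background}
An environment $\omega$ assigns to each $\x\in\Z^2$ a probability vector $\omega(\x,\cdot)$ on $\{\pm e_1,\pm e_2\}$. The random walk in this environment (RWRE) is the Markov chain $X$ which jumps from $\x$ to $\x+e$ with probability $\omega(\x,e)$. Its law when started at $\x$ is the quenched law $P^\x_\omega$. The environment is drawn once from a law $P$, with expectation $E$, and does not change in time. The annealed law is $\prob^\x=E[P^\x_\omega]$. We write $E^\x_\omega$ and $\E^\x$ for the corresponding expectations, and $d(\x,\omega)=\sum_e\omega(\x,e)e$ for the local drift.

\subsubsection{Ballisticity}
We make the following assumptions throughout.
\begin{itemize}
\item The vectors $\omega(\x,\cdot)$ are i.i.d., and $\omega(\x,e)\ge\kappa$ for a constant $\kappa>0$.
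\item Sznitman's condition $(T)$ holds in direction $e_1$. That is, for all unit vectors $l$ near $e_1$, the $\prob^0$-probability of leaving $\{|\x\cdot l|<n\}$ on the negative side decays exponentially in $n$.
\end{itemize}
Then $X_n/n$ converges to a deterministic $v$ with $v\cdot e_1>0$ \cite{Sz01,Sz02}. Since $(T)$ in one direction implies $(T)$ in every direction $l$ with $l\cdot v>0$, the choice of $e_1$ costs no generality. The condition allows traps and strong disorder. A recent preprint \cite{OAI} derives positive speed from directional transience alone, but we will use the exponential moments that $(T)$ provides.

We call the coordinates of a site its \emph{level} and its \emph{height}. Let $T_n$ be the hitting time of level $n$, and put
\[
Y_n=X_{T_n}\cdot e_2,\qquad \vartheta=\frac{v\cdot e_2}{v\cdot e_1},\qquad D=\lim_{n\to\infty}\frac{\Var_{\prob^0}(Y_n)}n\in(0,\infty).
\]

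\subsubsection{Quenched and annealed laws}
On the diffusive scale the two laws are close. The quenched central limit theorem was proved in \cite{BZ,RAS}. Berger, Cohen and Rosenthal \cite{BCR} showed for $d\ge4$ that the quenched heat kernel is asymptotically the annealed one times the invariant density of the environment viewed from the particle. They expected this density not to exist in the plane, where two walks intersect often. Peretz \cite{Per} showed that it does exist, and that the local limit theorem holds for $d=2,3$ as well.

On the scale of large deviations the laws separate. Yilmaz and Zeitouni \cite{YZ} found a class of environments in $d=2,3$ whose quenched and annealed rate functions differ arbitrarily close to $v$. This raises two questions. At which scale do planar intersections destroy the agreement of the two laws, and what replaces it?

\subsubsection{The KPZ class}
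Answers are known when the environment is resampled at each time step. Barraquand and Corwin \cite{BC} found Tracy--Widom fluctuations for the exactly solvable Beta environment. A crossover governed by the Kardar--Parisi--Zhang (KPZ) equation at distance $N^{3/4}$ was predicted in \cite{LDT,BLD} and proved for general space-time environments in \cite{DDP,Par}. For static environments, Groisman, Ram\'irez, Saglietti and Zaninovich \cite{GRSZ} recently proved KPZ universality for large deviations close to a coordinate axis. We know of no such result near the typical trajectory, where the walk backtracks and revisits sites.

Let $Z$ solve the stochastic heat equation $\partial_tZ=\frac12\partial_x^2Z+Z\dot W$ with $Z(0,\cdot)=\delta_0$, where $\dot W$ is space-time white noise. Then $\log Z$ is the narrow wedge solution of the KPZ equation. Set
\[
\mathcal R(t,x)=Z(t,x)\big/\mathbf E Z(t,x).
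\]
This field is positive and continuous, stationary in $x$, and tends to $1$ in probability as $t\to0$.

\begin{theorem}[\cite{ACQ} for one point, \cite{QS,Vir} in general]\label{thm:ACQ}
As $t\to\infty$, the finite-dimensional distributions of
\[
h\mapsto (t/2)^{-1/3}\big(\log\mathcal R(t,2^{1/3}t^{2/3}h)+t/24\big)
\]
converge to those of the Airy$_2$ process, whose marginal is the GUE Tracy--Widom law.
\end{theorem}

\subsection{Main results}
The first theorem identifies the effective strength of the disorder. For space-time environments, Gaussian fluctuations of the quenched mean on this scale were proved in \cite{BRS}.

\begin{theorem}\label{thm:mean}
There are $\sigma\ge0$ and $c>0$ such that
\[
\Var(E^0_\omega Y_N)=\sigma^2\sqrt{N/(\pi D)}+O(N^{1/2-c}),
\]
and $N^{-1/4}(E^0_\omega Y_N-\vartheta N)$ converges in law to a centered Gaussian of variance $\sigma^2/\sqrt{\pi D}$. Moreover, $\sigma=0$ if and only if $d(0,\omega)\in\R v$ almost surely.
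\end{theorem}

For $x>0$ define
\[
\mathcal Q_N(x)=\frac{P^0_\omega(Y_N\ge\vartheta N+x)}{\prob^0(Y_N\ge\vartheta N+x)}.
\]
Our main result is a strong approximation of this ratio.

\begin{theorem}\label{thm:coupling}
There is an absolute constant $\epsilon>0$ with the following property. Assume $\sigma>0$, let $N^{3/4-\epsilon}\le x_N\le N^{3/4+\epsilon}$, and put
\[
\T_N=\frac{\sigma^4x_N^4}{D^5N^3}.
\]
For each $N$ one can couple $\omega$ with $\mathcal R(\T_N,\cdot)$ so that, for every sequence $|h_N|\le N^{1/2+\epsilon}$,
\[
\frac{\mathcal Q_N(x_N+h_N)}{\mathcal R\big(\T_N,h_N\sqrt{\T_N/(DN)}\big)}\longrightarrow1\quad\text{in probability.}
\]
\end{theorem}

The time $\T_N$ may grow like a power of $N$. Combining Theorems \ref{thm:ACQ} and \ref{thm:coupling} therefore gives all three regimes at once.

\begin{theorem}\label{thm:TW}
Under the assumptions of Theorem \ref{thm:coupling}, the following hold.
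\begin{enumerate}
\item If $x_N/N^{3/4}\to0$, then $\mathcal Q_N(x_N)\to1$ in probability.
\item If $x_N/N^{3/4}\to x\in(0,\infty)$, then $\log\mathcal Q_N(x_N)$ converges in law to $\log\mathcal R(\sigma^4x^4/D^5,0)$.
\item If $x_N/N^{3/4}\to\infty$, then
\[
\frac{\log\mathcal Q_N(x_N)+\T_N/24}{(\T_N/2)^{1/3}}
\]
converges in law to the GUE Tracy--Widom distribution. With $\mathcal Q_N$ evaluated at $x_N+2^{1/3}\T_N^{1/6}\sqrt{DN}\,h$, the finite-dimensional distributions in $h$ converge to those of the Airy$_2$ process.
\end{enumerate}
\end{theorem}

\begin{remark}
Downward deviations follow by reflection. The results concern the exit law on a line, and we do not treat the position at a fixed time. Our $\epsilon$ is very small. We expect part 3 to hold for all $N^{3/4}\ll x_N\ll N$, but do not prove this.
\end{remark}

\subsection{Remarks on the proofs and structure of the paper}
We tilt the walk by $e^{\theta Y_n}$ with $\theta\approx x_N/(DN)$. As in \cite{LDT,BLD,DDP}, the tilt turns the random lateral displacement into a multiplicative noise of strength $\theta$. We reveal the environment from left to right, following \cite{BS,Ber,Per}, and absorb backtracking into a local corrector. Apart from regeneration theory, the only RWRE input is a weak form of the intersection bound of \cite{BZ,Per}.

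Second moments cannot reach the Tracy--Widom regime directly, because they grow exponentially in $\T_N$. We use them only on blocks that are short on the KPZ time scale. A change of tilt converts the additive error in one block into a relative error, and positivity lets us multiply these errors over polynomially many blocks. For directed polymers, Tracy--Widom limits in a polynomial window were obtained by a different method, moment matching, in \cite{KQ}.

Section \ref{sec:prelim} collects the inputs, and Section \ref{sec:second} proves a second moment bound under the tilt. Section \ref{sec:hk} factors the tilted quenched kernel into a smooth profile and a local density. Section \ref{sec:noise} constructs the white noise and proves Theorem \ref{thm:mean}, except for the criterion for $\sigma>0$, which is in the appendix. Section \ref{sec:main} proves Theorem \ref{thm:coupling}.

The constants $c,C>0$ may depend on $P$ and change between occurrences. The norm $\|\cdot\|$ is that of $\ell^2(\Z)$ or $L^2(\R)$, and $\hat\mu(s)=\sum_x\mu(x)e^{isx}$, or the analogous integral.

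\section{Preliminaries}\label{sec:prelim}
\subsection{Scales}
Let $N$ be large, let $a=10^{-6}$, and put
\[
r=\lceil N^\rho\rceil,\qquad L=\lceil N^{1/1000}\rceil,\qquad w=L^{55},\qquad \ell=L\lceil N^{1-a}/L\rceil .
\]
We write $A\lesssim B$ if $A\le Cr^{C_0}B$ with an absolute exponent $C_0$ that does not depend on $\rho$. The constant $\rho>0$ is chosen last, so small that all these factors $r^{C_0}$ are at most $N^{a/100}$. We then take $\epsilon=\rho/10$. All tilts satisfy $|\theta|\le rN^{-1/4}$, so that
\begin{equation}\label{eq:small}
\theta^2\sqrt\ell\lesssim N^{-a/2}.
\end{equation}
A number is \emph{negligible} if it is $O(e^{-cr})$. A random variable is negligible if each of its $L^p$ norms, $p<\infty$, is negligible. This property survives sums of polynomially many terms.

\subsection{Regenerations and intersections}
Let $\F_k$ be generated by the environment at levels $<k$. Let $\tau_1<\tau_2<\cdots$ be the positive times at which the walk reaches a new maximal level below which it never goes again.

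\begin{theorem}[\cite{SZ,Sz01}]\label{thm:regen}
All $\tau_j$ are finite. Condition on the path up to $\tau_j$ and on the environment strictly to the left of $X_{\tau_j}$. Then the rest of the path and of the environment, seen from $X_{\tau_j}$, has a fixed law $\hat\prob$. The diameters of $X[0,\tau_1]$ and $X[\tau_1,\tau_2]$ have exponential tails.
\end{theorem}

\begin{theorem}[\cite{BZ}, {\cite[Proposition 3.1]{Per}}]\label{thm:int}
For all $n\ge1$, $\ \sum_{|\x|_1\le n}E[P^0_\omega(X\text{ visits }\x)^2]\le Cn^{3/4}$.
\end{theorem}

Indeed, the cited proposition bounds the sum, before averaging, by $n^{3/4}$ outside an event of superpolynomially small probability, and the sum never exceeds $Cn^2$.

Let $(\mathsf L,\mathsf V)$ be distributed as $X_{\tau_2}-X_{\tau_1}$. By ellipticity it takes each of the values $(1,0)$, $(1,1)$, $(2,0)$ with positive probability. The equation $\hat\E e^{z\mathsf V-\Lambda(z)\mathsf L}=1$ defines an analytic function near $z=0$, with $\Lambda(0)=0$, $\Lambda'(0)=\vartheta$ and $\Lambda''(0)=D$. Let $B_n$ be the event that, for some $k<n$, the walk gets further than $r$ from $X_{T_k}$ in sup norm during $[T_k,T_{k+1}]$.

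\begin{lemma}\label{lem:renewal}
The following hold for small complex $z$ and small real $\theta$.
\begin{enumerate}
\item There are $\F_0$-measurable $h_z$, with $h_0=1$ and $Eh_z$ analytic, such that
\[
E\big|e^{-n\Lambda(z)}E[E^0_\omega e^{zY_n}\mid\F_0]-h_z\big|\le Ce^{-cn}.
\]
\item $\E^0[e^{\theta Y_n};B_n]\le Cne^{-cr}e^{n\Lambda(\theta)}$.
\item Let $\Pi_\x$ be the law of $(Y_n,\omega|_{[n-r,n)\times\Z})$ for a walk that regenerates at $\x$. If $\x$ and $\x'$ have levels at most $n-r-i$, then $\|\Pi_\x-\Pi_{\x'}\|_{TV}\le C|\x-\x'|/\sqrt i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The renewal equation gives
\[
\sum_{n\ge0}t^n\hat\E e^{zY_n}=\frac{\sum_{n\ge0}t^n\hat\E[e^{zY_n};\mathsf L>n]}{1-\hat\E[t^{\mathsf L}e^{z\mathsf V}]}.
\]
Numerator and denominator are analytic in a fixed disc of radius greater than $1$. By aperiodicity and Rouch\'e's theorem, the disc can be chosen so that the denominator has a single, simple zero $t=e^{-\Lambda(z)}$. Hence $\hat\E e^{zY_n}=e^{n\Lambda(z)}(\alpha(z)+O(e^{-cn}))$ with $\alpha$ analytic. Decomposing at $\tau_1$ proves part 1.

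Each $[T_k,T_{k+1}]$ lies in one regeneration piece, so $B_n$ forces a piece of diameter greater than $r$. Sum over the level at which this piece starts. After normalization by $e^{-\Lambda(\theta)}$ per level, the piece has tilted weight $O(e^{-cr})$, and the paths before and after it have weight $O(1)$. This proves part 2.

The regeneration points form a strongly aperiodic random walk on $\Z^2$. Two copies started at $\x$ and $\x'$ can thus be coupled to agree at step $\lfloor ci\rfloor$, except with probability $C|\x-\x'|/\sqrt i$. For small $c$ this step occurs below level $n-r$, except with probability $Ce^{-c'i}$. From there on we use the same path and environment, which proves part 3.
\end{proof}

We record two consequences. Part 1 with $z=\pm c/\sqrt n$ shows that
\begin{equation}\label{eq:loc}
\prob^0(|Y_n-\vartheta n|>r\sqrt n)\quad\text{is negligible.}
\end{equation}
Next, for the walk started at $(k,x)$ and for $j\le k+1$, let $\Pi^j_{k,x}$ be the conditional law given $\F_j$ of the pair in part 3. Outside an event of negligible probability, the first regeneration occurs within distance $r$. So if $(k,x)$ and $(k',x')$ are within distance $q$ and $k\le k'<n$, then
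\begin{equation}\label{eq:TV}
\|\Pi^j_{k,x}-\Pi^{j'}_{k',x'}\|_{TV}\le\frac{C(q+r)}{\sqrt{n-k'}}+\text{negligible}.
\end{equation}
For $n-k'\le4r$ this bound is trivial.

\subsection{Truncated kernels}
Let $K_{k,n}(x,y)$ be the $P_\omega^{(k,x)}$-probability that $Y_n=y$ and that, for each $k\le j<n$, the walk stays within distance $r$ of $X_{T_j}$ during $[T_j,T_{j+1}]$. Put
\[
K^\theta_{k,n}(x,y)=K_{k,n}(x,y)e^{\theta(y-x)-(n-k)\Lambda(\theta)}.
\]
By the Markov property these kernels compose. For $n-k\le N$, the mass missing from $K_{k,n}(x,\cdot)$ is negligible. This measure has range $r(n-k)$, and depends only on sites with level in $[k-r,n)$ and height within $r(n-k)$ of $x$. Among the sites at level $k$, it depends only on those within $2r^2$ of $x$.

Call $\mu_0$ \emph{admissible} if it is an $\F_0$-measurable probability measure on $\Z\cap[-N^2,N^2]$. We write
\[
\mu_k=\mu_0K^\theta_{0,k},\qquad A_k=E\|\mu_k\|^2 .
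\]
The kernel $K^\theta_{k,k+r}$ has range $r^2$ and mass at most $2$. Thus for any norm, and $n\ge k+r$,
\begin{equation}\label{eq:skip}
\|K^\theta_{k,n}(x,\cdot)\|\le2\max_{|x'-x|\le r^2}\|K^\theta_{k+r,n}(x',\cdot)\|,
\end{equation}
and the right side is independent of $\F_k$. For the same reason, if $k\ge r$ and each $b(x)\ge0$ is independent of $\F_{k-r}$, then
\begin{equation}\label{eq:dec}
E\sum_x\mu_k(x)^2b(x)\lesssim A_{k-r}\sup_xEb(x).
\end{equation}

\subsection{The stochastic heat equation}
Given a white noise $W$, consider
\[
\partial_tZ=\tfrac D2\partial_x^2Z-u\,\partial_xZ+\beta Z\dot W .
\]
Its fundamental solution is $p_{t-t'}(y-x)R_{t',t}(x,y)$, where $p_t$ is the Gaussian density with mean $ut$ and variance $Dt$. We use the following standard facts, which come from the chaos expansion \cite{AKQ,ACQ}.

The fundamental solutions compose. The factor $R_{t',t}$ has mean one, depends only on the noise during $[t',t]$, and does not depend on $u$. By shear invariance and scaling,
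\begin{equation}\label{eq:scale}
\big(R_{0,t}(0,y+h)\big)_h\overset{d}=\big(\mathcal R(\beta^4t/D,\beta^2h/D)\big)_h .
\end{equation}
If $\beta^2\sqrt t\le1$, then for each $q<\infty$,
\begin{equation}\label{eq:she}
\|R_{0,t}(x,y)-1\|_{L^q}\le C_q\beta t^{1/4},\qquad
\|R_{0,t}(x,y)-R_{0,t}(x',y)\|_{L^q}\le C_q\frac{|x-x'|^{1/2}}{t^{1/4}} .
\end{equation}
For $q=2$ these are computations with the local time of a Brownian bridge. Hypercontractivity reduces general $q$ to $q=2$, with $\beta$ replaced by $\beta\sqrt{q-1}$.

\section{Intersections under the tilt}\label{sec:second}
The aim of this section is the following bound.

\begin{proposition}\label{prop:A}
For admissible $\mu_0$, $|\theta|\le rN^{-1/4}$ and $n\le2\ell$, we have $A_n\lesssim(n+1)^{-1/2}$.
\end{proposition}

We first construct the corrector. For $|z|\le r^{-2}$ let
\begin{gather*}
Q^n_z(k,x)=\sum_yK_{k,k+n}(x,y)\big(e^{z(y-x)-n\Lambda(z)}-1\big),\qquad H_z(k,x)=1+E[Q^r_z(k,x)\mid\F_k],\\
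\Xi_z(k,x)=E[Q^{r+1}_z(k,x)\mid\F_{k+1}]-E[Q^{r+1}_z(k,x)\mid\F_k],\qquad \xi(k,x)=\partial_z\Xi_z(k,x)\big|_{z=0}.
\end{gather*}
The functions $H_z$ and $\Xi_z$ are analytic in $z$, and
\[
|H_z-1|+|\Xi_z|\le Cr^2|z|,\qquad|\xi|\le Cr^2,\qquad|\Xi_z-z\xi|\le Cr^4|z|^2 .
\]

\begin{lemma}\label{lem:corr}
We have
\[
\sum_yK_{k,k+1}(x,y)e^{z(y-x)-\Lambda(z)}H_z(k+1,y)=H_z(k,x)+\Xi_z(k,x)+e_z(k,x),
\]
where $e_z(k,x)$ is negligible, uniformly in $z$, and independent of $\F_{k-r}$.
\end{lemma}
\begin{proof}
Up to the missing mass of $K_{k,k+r+1}(x,\cdot)$, the left side equals $1+E[Q^{r+1}_z\mid\F_{k+1}]$. The conditional expectations of $Q_z^{r+1}$ and $Q^r_z$ given $\F_k$ differ negligibly, by Lemma \ref{lem:renewal} with $n=r$ and $n=r+1$. All terms are bounded and involve only levels $\ge k-r$.
\end{proof}

For $|s|\le r^{-3}$, set $z=\theta+is$ and
\[
\lambda(s)=\Lambda(z)-\Lambda(\theta),\qquad M_k(s)=\sum_x\mu_k(x)e^{isx}H_z(k,x).
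\]
Then $\operatorname{Re}\lambda(s)\le-cs^2$, and iterating Lemma \ref{lem:corr} gives
\begin{equation}\label{eq:duh}
M_n(s)=e^{n\lambda(s)}M_0(s)+\sum_{k<n}e^{(n-k)\lambda(s)}\sum_x\mu_k(x)e^{isx}(\Xi_z+e_z)(k,x).
\end{equation}

Three estimates will be applied to this formula repeatedly. Suppose that each $\Psi(k,x)$ is $\F_{k+1}$-measurable and bounded by $b_k$. Suppose also that, given $\F_k$, it is centered and depends only on sites within $2r^2$ of $(k,x)$. Then for $\F_k$-measurable $f_k$,
\begin{equation}\label{eq:mart}
E\Big|\sum_{k,x}f_k(x)\Psi(k,x)\Big|^2\le Cr^2\sum_kb_k^2\,E\|f_k\|^2 .
\end{equation}
This applies to $\Xi_z$ and to $\xi$. Second, the terms containing $e_z$ in \eqref{eq:duh} have total second moment at most $Ce^{-cr}(1+\max_{k<n}A_k)$. For $k\ge r$ this follows from Cauchy--Schwarz and \eqref{eq:dec}, and for $k<r$ from $\mu_k\le2$. Third, let $r^3\le w'\le1/|\theta|$. The $j$th Taylor coefficient of $H_z$ is at most $Cr^{2j}$, so Plancherel's theorem, applied term by term, gives
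\begin{equation}\label{eq:planch}
\int_{|s|\le1/w'}|M_n-\hat\mu_n|^2\,ds\lesssim w'^{-2}\|\mu_n\|^2 .
\end{equation}
Together, for $S\subset[-1/w',1/w']$,
\begin{equation}\label{eq:four}
\int_SE|\hat\mu_n-e^{n\lambda}M_0|^2ds\lesssim\frac{A_n}{w'^2}+\sum_{k<n}A_k\int_S(\theta^2+s^2)e^{-c(n-k)s^2}ds+e^{-cr}\Big(1+\max_{k<n}A_k\Big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:A}]
Let $m_*=r^{C_1}$, with an integer $C_1\ge2$ to be chosen. Theorem \ref{thm:int} gives $\sum_{k\le n}E\|K_{0,k}(0,\cdot)\|^2\le C(rn)^{3/4}$. Hence some $m\in[m_*,2m_*]$ satisfies $E\|K_{0,m}(0,\cdot)\|^2\lesssim m_*^{-1/4}$.

Let $n\ge8m_*$, $k=n-m-r$ and $w'=r(m+r)$. The kernel $K^\theta_{k,n}$ has range $w'$ and is at most $2K_{k,n}$. Split $\Z$ into intervals $I$ of length $w'$. By conditional Minkowski and \eqref{eq:skip},
\[
A_n\lesssim m_*^{-1/4}E\sum_I\mu_k(I)^2\lesssim m_*^{-1/4}w'\int_{|s|\le1/w'}E|\hat\mu_k|^2ds .
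\]
For the last step, convolve $\mu_k\ge0$ with a Fej\'er kernel that has spectrum in $[-1/w',1/w']$ and is at least $c/w'$ on $[-w',w']$.

Suppose that $A_j\le\Gamma(j+1)^{-1/2}$ for all $j<n$, where $\Gamma\ge1$. The integral in the $j$th term of \eqref{eq:four}, applied at time $k$, is at most
\[
C\theta^2(k-j)^{-1/2}+C(w'^2+k-j)^{-3/2}.
\]
Summing over $j$, and using $k\ge n/2$, we get
\[
A_n\lesssim(n+1)^{-1/2}\Big[w'+\Gamma\big(m_*^{-1/4}+w'\theta^2\sqrt\ell+e^{-cr}\big)\Big].
\]
The power of $r$ hidden here does not depend on $C_1$. Choose $C_1$ so large that $m_*^{1/4}$ exceeds it by a factor $r$. By \eqref{eq:small}, the full coefficient of $\Gamma$ is then below $1/2$. Since $A_n\le4$ for $n\le8m_*$, the induction closes with $\Gamma$ an absolute power of $r$.
\end{proof}

A first consequence is concentration in windows of width $1/\theta$.

\begin{lemma}\label{lem:end}
Let $N^{-1/4}/r\le\theta\le rN^{-1/4}$ and $\ell\le n\le2\ell$. Fix a Schwartz function $\psi$, and let $p$ be the Gaussian density with mean $n\Lambda'(\theta)$ and variance $Dn$. For admissible $\mu_0$ and $y_0\in\R$,
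\[
E\Big|\theta\sum_y\mu_n(y)\psi(\theta(y-y_0))-\Big(\int\psi\Big)\sum_x\mu_0(x)p(y_0-x)\Big|^2\lesssim N^{-a/2}n^{-1}.
\]
\end{lemma}
\begin{proof}
The first term equals $(2\pi)^{-1}\int_\R\hat\mu_n(s)e^{-isy_0}\hat\psi(-s/\theta)\,ds$. Restricting to $|s|\le\theta^{1/2}$ makes a superpolynomially small error. By Cauchy--Schwarz and \eqref{eq:planch}, replacing $\hat\mu_n$ by $M_n$ makes a mean square error $\lesssim\theta^2n^{-1/2}$.

Now insert \eqref{eq:duh}. Since $|z\hat\psi(-s/\theta)|\le C\theta$, the martingale part has second moment
\[
\lesssim\sum_{k<n}A_k\frac{\theta^2}{n-k}\lesssim\theta^2n^{-1/2}.
\]
In the remaining term, replace $M_0$ by $\hat\mu_0$, $\hat\psi$ by $\hat\psi(0)$, and $\lambda(s)$ by $is\Lambda'(\theta)-Ds^2/2$. This produces the stated Gaussian with an error $\lesssim n^{-1/2}(\theta+(\theta\sqrt n)^{-1})$. We conclude by \eqref{eq:small}.
\end{proof}

\section{Quenched heat kernel estimates}\label{sec:hk}
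Put $k_j=jL$, and call the levels $[k_j,k_{j+1})$ the $j$th \emph{layer}. Fix a smooth even $\chi:\R\to[0,1]$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Define $\varphi$ on $\R$ by $\hat\varphi(s)=\chi(ws)$, and set
\[
u_j=\mu_{k_j}*\varphi .
\]
This function is band-limited, so its norms on $\Z$ and on $\R$ agree. For $k$ in layer $j$, set
\[
\pi_k(y)=\sum_xK_{k_j+r,k}(x,y)\quad\text{if }k\ge k_j+r,\qquad\pi_k=0\quad\text{otherwise.}
\]
The field $\pi_k$ depends only on layer $j$. It is a finite-volume version, at hitting times, of the invariant density of \cite{BCR,Per}. The next proposition is a local limit theorem with this prefactor under the tilt.

\begin{proposition}\label{prop:fact}
For $w^3\le k_j\le2\ell-L$,
\[
\sum_{k=k_j}^{k_{j+1}-1}E\|\mu_k-u_j\pi_k\|^2\lesssim L^{7/8}k_j^{-1/2}.
\]
\end{proposition}

We first show that the quenched kernel forgets its starting point.

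\begin{lemma}\label{lem:forget}
Let $L^{3/4}\le m\le L$ and $|x-x'|\le q:=\lceil L^{1/4}\rceil$. Then
\[
E\|K_{0,m}(x,\cdot)-K_{r,m}(x',\cdot)\|^2\lesssim L^{-1/4}m^{-1/2}.
\]
\end{lemma}
\begin{proof}
Let $n=\lfloor m/2\rfloor$, and let $\mathcal H$ be generated by the levels $\ge n$. The $\ell^2$-valued variable $\Phi=K_{n,m}(Y_n,\cdot)$ is a function of $\mathcal H$ and of the pair $(Y_n,\omega|_{[n-r,n)\times\Z})$, and this pair is independent of $\mathcal H$. By \eqref{eq:skip} and Proposition \ref{prop:A}, we have $\|\Phi\|\le S(Y_n)$ for an $\mathcal H$-measurable field $S$ with $ES(y)^2\lesssim m^{-1/2}$. So, by Minkowski's inequality, for a fixed signed measure $\Pi$ on pairs,
\begin{equation}\label{eq:mink}
E\Big\|\int\Phi\,d\Pi\Big\|^2\lesssim m^{-1/2}\|\Pi\|_{TV}^2 .
\end{equation}

Consider the martingale $F_k=E[K_{0,m}(x,\cdot)\mid\F_k\vee\mathcal H]$, $0\le k\le n$. Its increments are $\sum_yK_{0,k}(x,y)\Psi_k(y)$, where
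\[
\Psi_k(y)=E[K_{k,m}(y,\cdot)\mid\F_{k+1}\vee\mathcal H]-E[K_{k,m}(y,\cdot)\mid\F_k\vee\mathcal H].
\]
Given $\F_k\vee\mathcal H$, the $\Psi_k(y)$ are centered, and they are independent at distances above $4r^2$. Up to a negligible error, $\Psi_k(y)=\int\Phi\,d(\Pi^{k+1}_{k,y}-\Pi^k_{k,y})$. Hence \eqref{eq:TV}, \eqref{eq:mink} and Proposition \ref{prop:A} give
\[
E\|F_n-F_0\|^2\lesssim\sum_{k<n}(k+1)^{-1/2}\frac{m^{-1/2}}{n-k}\lesssim m^{-1}.
\]
The same bound holds for the martingale of $K_{r,m}(x',\cdot)$, started at $k=r$. By \eqref{eq:TV} and \eqref{eq:mink}, the two initial values differ by $\lesssim q^2m^{-3/2}$ in mean square. Finally, $m^{-1/2}+q^2/m\le CL^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fact}]
Write $\nu=\mu_{k_j}$ and $u=u_j$, and count levels from $k_j$. Let $J$ be a kernel of range at most $2Lr$, and let $J'$ be its restriction to $|y-x-\vartheta m|>Cr\sqrt m$. Cauchy--Schwarz gives
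\begin{equation}\label{eq:cs}
\|fJ\|^2\le C\sum_xf(x)^2\big(r\sqrt m\,\|J(x,\cdot)\|^2+Lr\|J'(x,\cdot)\|^2\big).
\end{equation}
For the kernels below, $\|J'(x,\cdot)\|$ is negligible by \eqref{eq:loc}. Proposition \ref{prop:A} with $\theta=0$ therefore yields
\begin{equation}\label{eq:l2}
E\|fK_{r,m}\|^2\lesssim E\|f\|^2\quad\text{for }\F_0\text{-measurable }f,\qquad E\pi_m(y)^2\lesssim1 .
\end{equation}
The second bound follows from the same Cauchy--Schwarz inequality at a single $y$, by stationarity. In particular, the levels $m<L^{3/4}$ contribute $\lesssim L^{3/4}k_j^{-1/2}$.

For $m\ge L^{3/4}$, let $\bar\nu$ be the convolution of $\nu$ with the uniform law on $\{0,\dots,q-1\}$. We pass along the chain
\[
\nu K^\theta_{0,m}\ \to\ \nu K_{0,m}\ \to\ \bar\nu K_{r,m}\ \to\ uK_{r,m}\ \to\ u\pi_m ,
\]
and check that each step costs $\lesssim L^{-1/8}k_j^{-1/2}$ in mean square.

The first step changes every entry by a factor $1+O(|\theta|Lr)$. For the second, apply \eqref{eq:cs} with
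\[
J(x,\cdot)=K_{0,m}(x,\cdot)-q^{-1}\sum_{0\le i<q}K_{r,m}(x+i,\cdot),
\]
and then use \eqref{eq:dec} and Lemma \ref{lem:forget}.

For the third step, by \eqref{eq:l2} it is enough to bound $E\|\bar\nu-u\|^2$. The Fourier multiplier taking $\nu$ to $\bar\nu-u$ is $O(q/w)$ for $|s|\le1/(2w)$, and $O(L^{-1/8})$ for $L^{-1/8}\le|s|\le\pi$. It is bounded on the remaining set $S$. There \eqref{eq:four}, Proposition \ref{prop:A} and $k_j\ge w^3$ give
\[
\int_SE|\hat\nu|^2ds\lesssim k_j^{-1/2}\Big(L^{-1/4}+\int_S(\theta^2s^{-2}+1)\,ds\Big)\lesssim L^{-1/8}k_j^{-1/2}.
\]

The last difference is at most $\pi_m(y)\max_{|x-y|\le Lr}|u(x)-u(y)|$. Here $u$ is independent of $\pi_m$ and $\|u'\|\le\|\nu\|/w$. So this step costs $\lesssim(L/w)^2k_j^{-1/2}$.
\end{proof}

\section{The noise and the quenched mean}\label{sec:noise}
\begin{proposition}\label{prop:noise}
There is a number $0\le\sigma_N\lesssim1$ and, on an extension of the probability space, a white noise $W$ on $[0,\infty)\times\R$ with the following properties. The restrictions of $(\omega,W)$ to the layers are i.i.d.\ and independent of $\F_0$. For all $\theta$, all admissible $\mu_0$, $|s|\le1/w$ and $w^3\le k_j\le2\ell-L$,
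\begin{equation}\label{eq:noise}
E\Big|\sum_{k=k_j}^{k_{j+1}-1}\sum_x\mu_k(x)e^{isx}\xi(k,x)-\sigma_N\int_{k_j}^{k_{j+1}}\!\!\int u_j(x)e^{isx}W(dt,dx)\Big|^2\lesssim L^{7/8}k_j^{-1/2}.
\end{equation}
\end{proposition}

Both terms in \eqref{eq:noise} are centered given the earlier layers. Errors from different layers are therefore orthogonal.

\begin{proof}
For a given layer put $\mathcal N(x)=\sum_k\pi_k(x)\xi(k,x)$, with $k$ ranging over the layer. This field depends only on that layer. It is stationary, centered, bounded by $L^3$, and independent at distances above $L^2$. Define
\[
\sigma_N^2=L^{-1}\sum_xE[\mathcal N(0)\mathcal N(x)].
\]
Then $\sigma_N\lesssim1$ by \eqref{eq:mart} and \eqref{eq:l2}.

Cut $\Z$ into intervals $I$ of length $L^{48}$, and each $I$ into $L^{36}$ pieces of length $L^{12}$. Remove the last $L^2$ sites of every piece. The sums of $\mathcal N$ over the shortened pieces are i.i.d., bounded by $L^{15}$, and have variance $\sigma_N^2L^{13}+O(L^{10})$.

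Embed the sums belonging to $I$ in a Brownian motion by Skorokhod's method. The total embedding time has mean $\sigma_N^2L^{49}+O(L^{46})$ and standard deviation $O(L^{18}L^{30})$. So their total can be coupled, with mean square error $O(L^{48})$, to a centered Gaussian $g_I$ of variance $\sigma_N^2L^{49}$. Do this independently for all intervals and layers, and choose $W$ so that $\sigma_NW(\text{layer}\times I)=g_I$. The sums over the removed blocks of sites are independent of each other, with total variance $O(L^{46})$ in each $I$.

Let $f(x)=u_j(x)e^{isx}$, which is independent of layer $j$. By \eqref{eq:mart} and Proposition \ref{prop:fact}, we may replace the double sum in \eqref{eq:noise} by $\sum_xf(x)\mathcal N(x)$. Let $\bar f$ be the step function that agrees with $f$ at the left end of each $I$. The spectrum of $f$ lies in $[-2/w,2/w]$, so $\|f-\bar f\|\le CL^{-7}\|u_j\|$, both on $\Z$ and on $\R$. Replacing $f$ by $\bar f$ in the sum and in the stochastic integral thus costs $\lesssim k_j^{-1/2}$. With $\bar f$ in place of $f$, their difference has second moment at most
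\[
CL^{48}\sum_IE|\bar f(I)|^2=CE\|\bar f\|^2\lesssim k_j^{-1/2},
\]
where $\bar f(I)$ is the value of $\bar f$ on $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
Take $\theta=0$, $\mu_0=\delta_0$ and $\ell/4\le n\le\ell$. Differentiate the identity of Lemma \ref{lem:corr} at $z=0$. The derivative of $e_z$ is negligible by Cauchy's formula. Multiplying by $\mu_k(x)$ and summing gives
\[
E^0_\omega Y_n-\vartheta n=\sum_{k<n}\sum_x\mu_k(x)\xi(k,x)+O(r^2)+\text{negligible}.
\]
The levels below $w^3$ and the last incomplete layer contribute variance $\lesssim w^{3/2}$. To the other layers apply \eqref{eq:noise} with $s=0$.

Let $\bar u_j$ be the deterministic function with Fourier transform $\chi(ws)e^{k_j\lambda(s)}$. For $k_j\ge w^3$, \eqref{eq:four} gives $E\|u_j-\bar u_j\|^2\lesssim k_j^{-1/2}/w$, while $\|\bar u_j\|^2=(4\pi Dk_j)^{-1/2}(1+O(1/w))$. Replacing $u_j$ by $\bar u_j$, we obtain a standard Gaussian $G$ with
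\begin{equation}\label{eq:gauss}
\big\|n^{-1/4}(E^0_\omega Y_n-\vartheta n)-\sigma_N(\pi D)^{-1/4}G\big\|_{L^2}\lesssim L^{-1/16}.
\end{equation}

For every large $n$ there is an $N$ with $[n,2n]\subset[\ell/4,\ell]$. By \eqref{eq:gauss}, the standard deviation of $n^{-1/4}E^0_\omega Y_n$ oscillates by $\lesssim L^{-1/16}$ on this interval. These bounds decay geometrically along dyadic $n$. So the standard deviation converges at a polynomial rate to a limit, which we call $\sigma(\pi D)^{-1/4}$, and
\begin{equation}\label{eq:sigma}
|\sigma_N-\sigma|\lesssim L^{-1/16}.
\end{equation}
Asymptotic normality follows from \eqref{eq:gauss}. The criterion for $\sigma=0$ is proved in Appendix \ref{sec:pos}.
\end{proof}

By \eqref{eq:sigma}, the estimate \eqref{eq:noise} remains true with $\sigma$ in place of $\sigma_N$.

\section{Comparison with the stochastic heat equation}\label{sec:main}
Let $x_N$ be as in Theorem \ref{thm:coupling}. Define $\theta$, $\vv$ and $\beta$ by
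\[
\vv=\Lambda'(\theta)=\vartheta+\frac{x_N}N,\qquad\beta=\frac{\sigma x_N}{DN}=\sigma\theta(1+O(\theta)).
\]
Note that $\T_N=\beta^4N/D$. Let $R$ be built from $\beta$ and the noise $W$ of Proposition \ref{prop:noise}. Let $p^\gamma_t$ be the Gaussian density with mean $(\vv+D\gamma)t$ and variance $Dt$, and put
\[
\mathcal Z^\gamma_{t',t}(x,y)=p^\gamma_{t-t'}(y-x)R_{t',t}(x,y).
\]
We omit $\gamma$ when it is zero. A change of tilt acts in the same way on both models. For $n\le N$ and $|\gamma|\le N^{-0.49}$, let
\[
\Theta=\exp\big(-\gamma(y-x)+n(\gamma\vv+D\gamma^2/2)\big).
\]
Then, at the point $(x,y)$,
\begin{equation}\label{eq:retilt}
K^\theta_{0,n}=\Theta K^{\theta+\gamma}_{0,n}\big(1+O(N^{-1/5})\big),\qquad\mathcal Z_{0,n}=\Theta\mathcal Z^\gamma_{0,n}.
\end{equation}

\begin{proposition}\label{prop:block}
Let $|\gamma|\le N^{-0.49}$, let $\mu_0$ be admissible, and let $J$ be an interval of length at most $\sqrt\ell$. Then
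\[
E\big|\mu_0K^{\theta+\gamma}_{0,\ell}(J)-\mu_0\mathcal Z^\gamma_{0,\ell}(J)\big|^2\le N^{-100a}.
\]
\end{proposition}

The same statement holds from any level that is a multiple of $L$.

\begin{proof}[Proof of Theorem \ref{thm:coupling} assuming Proposition \ref{prop:block}]
Put $y_0=\vv N+h_N$ and $\mu_0=\delta_0$. Let
\[
\phi(y)=e^{-\theta(y-y_0)}\mathbf 1_{y\ge y_0}.
\]
We will several times bound $t\mapsto e^{-t}\mathbf 1_{t\ge0}$ above and below by Schwartz functions whose integrals are arbitrarily close to $1$.

\emph{Step 1: reduction.} By Lemma \ref{lem:renewal}(2),
\[
e^{\theta y_0-N\Lambda(\theta)}P^0_\omega(Y_N\ge y_0)=\langle\mu_N,\phi\rangle+(\text{a nonnegative term with negligible mean}).
\]
For the annealed probability, use the tilt $\theta+\gamma$ with $\gamma=h_N/(DN)$. Fourier inversion with Lemma \ref{lem:renewal}(1) and the Schwartz bounds, followed by a change back to the tilt $\theta$, gives
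\[
e^{\theta y_0-N\Lambda(\theta)}\prob^0(Y_N\ge y_0)=(1+o(1))\,\theta^{-1}p_N(y_0).
\]
In view of \eqref{eq:scale}, it remains to prove that
\begin{equation}\label{eq:goal}
\theta\langle\mu_N,\phi\rangle\big/\mathcal Z_{0,N}(0,y_0)\to1\quad\text{in probability}.
\end{equation}
We have $\T_N\le CN^{4\epsilon}$ and $p_N(y_0)\ge\exp(-CN^{2\epsilon})$. By Theorem \ref{thm:ACQ} and the positivity of $\mathcal R$, the denominator exceeds $\exp(-N^{5\epsilon})$ with probability tending to one. Since $r\ge N^{10\epsilon}$, nonnegative terms with negligible mean can be discarded from both models.

\emph{Step 2: cells.} Write $N=j_*\ell+n$ with $\ell\le n<2\ell$, so $j_*\le N^a$. Put $\eta=N^{-5a}$, and divide $\R$ into cells of length $\eta\sqrt\ell$. Denote the center of a cell $I$ by $x_I$. A transition from $I$ to $J$ over $\ell$ levels is \emph{allowed} if
\[
|x_J-x_I-\vv\ell|\le r\sqrt\ell .
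\]
Let $\mu^*_j$ and $\nu^*_j$ be the measures at level $j\ell$ obtained from $\delta_0$ by applying $K^\theta$ and $\mathcal Z$, respectively, while keeping only allowed transitions. In the final block of $n$ levels, keep only starting cells with $|y_0-x_I-\vv n|\le r\sqrt\ell$.

The discarded contributions to \eqref{eq:goal} have negligible mean. For $\mathcal Z$ this is a Gaussian tail bound. For the walk, a discarded path either deviates from slope $\vv$ by at least $r\sqrt\ell/2$ in some block, or ends where $\phi$ is negligible. In the first case apply Chernoff's bound in that block with the tilts $\theta\pm\ell^{-1/2}$. The expected tilted mass of that block, and of the stretches before and after it, is $\lesssim1$ by \eqref{eq:skip} for the $\ell^1$ norm and Lemma \ref{lem:renewal}(1).

\emph{Step 3: one block.} Fix $j<j_*$ and an allowed transition from $I$ to $J$. Let $\mu^I$ and $\nu^I$ be the restrictions of $\mu_j^*$ and $\nu^*_j$ to $I$, normalized to have mass one. If a restriction vanishes, use a point mass in $I$. The measure $\mu^I$ is admissible at level $j\ell$, and both measures are independent of the noise in the next block. We claim that, outside an event of probability $O(N^{-80a})$,
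\begin{equation}\label{eq:cell}
\mu^IK^\theta_{j\ell,(j+1)\ell}(J)=\big(1+O(N^{-2a})\big)\,\nu^I\mathcal Z_{j\ell,(j+1)\ell}(J).
\end{equation}

Choose $\gamma$ with $x_J-x_I=(\vv+D\gamma)\ell$, so $|\gamma|\le Cr/\sqrt\ell$. On $I\times J$, the factor $\Theta$ in \eqref{eq:retilt} is constant up to a relative error $O(r\eta)$. So we may use $K^{\theta+\gamma}$ and $\mathcal Z^\gamma$ instead. On $I\times J$ we also have $p^\gamma_\ell=(2\pi D\ell)^{-1/2}(1+O(\eta))$.

Apply \eqref{eq:she} with a large $q$, together with Minkowski's inequality and \eqref{eq:small}. Outside an event of probability $N^{-1}$,
\[
\nu^I\mathcal Z^\gamma(J)\ge c\eta,\qquad|\mu^I\mathcal Z^\gamma(J)-\nu^I\mathcal Z^\gamma(J)|\le\eta N^{-2a}.
\]
By Proposition \ref{prop:block} and Chebyshev's inequality,
\[
|\mu^IK^{\theta+\gamma}(J)-\mu^I\mathcal Z^\gamma(J)|\le\eta N^{-2a}
\]
outside an event of probability $N^{-86a}$. This proves \eqref{eq:cell}.

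At most $Cr^2N^{12a}$ triples $(j,I,J)$ can be reached by allowed transitions. So \eqref{eq:cell} holds for all of them with probability tending to one. All weights are nonnegative, and induction on $j$ gives
\begin{equation}\label{eq:prod}
\mu^*_{j_*}(I)=\big(1+O(N^{-a})\big)\nu^*_{j_*}(I)\quad\text{for every cell }I .
\end{equation}

\emph{Step 4: the final block.} Combine the retained cells into $O(r)$ groups of length of order $\sqrt\ell$. For a group $G$, choose $\gamma$ so that $(\vv+D\gamma)n$ is the displacement from its center to $y_0$. Change the tilt to $\theta+\gamma$. This replaces $\mu^*_{j_*}(x)$ by a multiple of $\mu^*_{j_*}(x)e^{\gamma x}$, and replaces $\theta$ by $\theta+\gamma$ in the definition of $\phi$.

Apply Lemma \ref{lem:end} to the normalized restriction of this measure to $G$, with the Schwartz upper and lower bounds. The main term in that lemma is now at least $cn^{-1/2}$. Chebyshev's inequality and a union bound over the groups therefore apply. Changing back with \eqref{eq:retilt}, we find that the retained part of $\theta\langle\mu_N,\phi\rangle$ is
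\[
(1+o(1))\sum_I\mu^*_{j_*}(I)\,p_n(y_0-x_I)
\]
in probability, where the sum is over retained cells. By the first bound in \eqref{eq:she}, the retained part of $\mathcal Z_{0,N}(0,y_0)$ is given by the same expression with $\nu^*_{j_*}$. Now \eqref{eq:prod} yields \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:block}]
In this proof $\mu_k$, $u_j$ and $\lambda$ refer to the tilt $\theta+\gamma$. Put
\[
Z(t)=\mu_0\mathcal Z^\gamma_{0,t},\qquad U_j=Z(k_j)*\varphi,\qquad\lambda_0(s)=i(\vv+D\gamma)s-Ds^2/2 .
\]
The mild form of the equation is
\begin{equation}\label{eq:mild}
\hat Z(t,s)=e^{t\lambda_0(s)}\hat\mu_0(s)+\beta\int_0^t\!\!\int e^{(t-t')\lambda_0(s)}Z(t',x)e^{isx}W(dt',dx).
\end{equation}
By \eqref{eq:she}, $E\|Z(t)\|^2\le Ct^{-1/2}$ for $t\le\ell$. Let $k_j\ge w^3$ and let $t$ be in layer $j$. It\^o's isometry in \eqref{eq:mild}, applied separately to $|s|\le1/w$ and $|s|\ge1/(2w)$, gives
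\begin{equation}\label{eq:ZU}
E\|Z(t)-U_j\|^2\le C\big(\beta^2w+L^2/w^2\big)k_j^{-1/2}\le CL^{-1}k_j^{-1/2}.
\end{equation}

Fix $n=k_j\in[w^3,\ell]$. We make five replacements in \eqref{eq:duh}. Each has squared norm $\lesssim L^{-1/8}n^{-1/2}$ in $L^2(P\otimes\mathbf 1_{|s|\le1/w}ds)$. We use \eqref{eq:mart}, Proposition \ref{prop:A}, and the bound
\[
\theta^2\sum_{k<n}A_k(n-k)^{-1/2}\lesssim\theta^2\le n^{-1/2}.
\]
\begin{enumerate}
\item Replace $M_n$ by $\hat\mu_n$, using \eqref{eq:planch}. Replace $M_0$ by $\hat\mu_0$, using $|M_0-\hat\mu_0|\lesssim1/w$. Drop the terms with $e_z$.
\item Replace $\Xi_z$ by $(\theta+\gamma)\xi$. The difference is $\lesssim|s|+\theta^2$, and the cost is $\lesssim n^{-1/2}/w+\theta^4$.
\item Drop the levels below $w^3$, at a cost $\lesssim\theta^2w^{3/2}n^{-1/2}$.
\item Replace $e^{n\lambda}$ by $e^{n\lambda_0}$, and $e^{(n-k)\lambda}$ by $e^{(n-k_i)\lambda_0}$ for $k$ in layer $i$. Here
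\[
|\lambda-\lambda_0|\le C(N^{-0.73}|s|+s^2/w),\qquad|\lambda_0|\le C/w .
\]
So the differences are at most $CL^{-1}e^{-cns^2}$ and $CL^{-1}e^{-c(n-k)s^2}$, respectively.
\item Replace the sum over each layer by the stochastic integral in \eqref{eq:noise}, and then replace $\sigma(\theta+\gamma)$ by $\beta$.
\end{enumerate}
The outcome is
\[
e^{n\lambda_0}\hat\mu_0+\beta\sum_{w^3\le k_i<n}e^{(n-k_i)\lambda_0}\int_{k_i}^{k_{i+1}}\!\!\int u_i(x)e^{isx}W(dt,dx).
\]
By \eqref{eq:ZU} and the estimates in items 3 and 4, the right side of \eqref{eq:mild} equals the same expression with $U_i$ in place of $u_i$, to the same accuracy. Hence $\mathcal E_j=E\|u_j-U_j\|^2$ satisfies
\[
\mathcal E_j\lesssim L^{-1/8}k_j^{-1/2}+\theta^2L\sum_{w^3\le k_i<k_j}(k_j-k_i)^{-1/2}\mathcal E_i .
\]
By \eqref{eq:small}, the sum can be absorbed in $\max_jk_j^{1/2}\mathcal E_j$. Thus $\mathcal E_j\lesssim L^{-1/8}k_j^{-1/2}$.

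Finally, $\|\mathbf 1_J-\mathbf 1_J*\varphi\|^2\le Cw$ on both $\Z$ and $\R$. By Cauchy--Schwarz, the quantity in the proposition is $\lesssim L^{-1/8}+w\ell^{-1/2}$. This suffices, since $L^{-1/8}\le N^{-125a}$.
\end{proof}

\appendix
\section{Positivity of $\sigma$}\label{sec:pos}
Put $\zeta(\x)=\x\cdot e_2-\vartheta\,\x\cdot e_1$. If $\zeta(d(0,\omega))=0$ almost surely, then $\zeta(X_j)$ is a quenched martingale. Hence $E^0_\omega Y_n=\vartheta n$ and $\sigma=0$.

Assume instead that $E\zeta(d(0,\omega))^2>0$. In this appendix $r=\lceil n^{\rho'}\rceil$ for an arbitrarily small $\rho'>0$. We use only Section \ref{sec:prelim}, which is valid for this $r$. We will prove that
\begin{equation}\label{eq:lower}
\Var(E^0_\omega Y_n)\ge r^{-C}\sqrt n,
\end{equation}
with $C$ independent of $\rho'$. If $\sigma$ were zero, this would contradict the error term in Theorem \ref{thm:mean}.

Let $h=r^8$, fix a level $l\in[n/4,n/2]$, and define
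\[
f_l(\x)=E[E^\x_\omega\zeta(X_{T_n})\mid\F_l],\qquad g=f_l-\zeta .
\]
The Markov property gives $f_l(\x)=E^\x_\omega f_l(X_S)$ for stopping times $S\le T_l$. By Lemma \ref{lem:renewal}(1), differentiated at $z=0$, replacing $T_n$ by $T_{l+r}$ changes $f_l$ negligibly. So for $k\le l$, the value $g(k,y)$ is negligibly close to
\[
\tilde g(k,y)=E\Big[\sum_{y'}K_{k,l+r}(y,y')\big(\zeta(l+r,y')-\zeta(k,y)\big)\Bigm|\F_l\Big].
\]
If $l-k\le4h$, this variable is at most $Chr$ in absolute value and depends on at most $Ch^2r$ sites.

Let $\partial_\x$ denote the change caused by resampling $\omega(\x,\cdot)$, and put $I(\x)=\partial_\x f_l(\x)$. If $\x$ has level below $l-r$, it affects $f_l$ on level $l$ only negligibly. Stopping the walk at $\x$ or at level $l$, we obtain
\begin{equation}\label{eq:infl}
\partial_\x f_l(\x')=P^{\x'}_\omega(X\text{ hits }\x\text{ before }T_l)\,I(\x)+\text{negligible}.
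\end{equation}
The point of this formula is that the influences of $\x$ on different starting points cannot cancel.

\emph{Step 1: some level has influence.} Take $\x$ at level $l-h$. Harmonicity of $f_l$ reads
\[
\sum_e\omega(\x,e)\big(g(\x+e)-g(\x)\big)=-\zeta(d(\x,\omega)).
\]
So $E|g(\x+e)-g(\x)|^2\ge c$ for some $e$. Let $\mathcal H$ be generated by the levels $\ge l-r$, and write
\[
g(\x)=E^\x_\omega[\zeta(X_{T_{l-r}})-\zeta(\x)]+E^\x_\omega g(X_{T_{l-r}}).
\]
The first term is independent of $\mathcal H$, and its mean changes negligibly when $\x$ is replaced by $\x+e$. In the second term, replace $g$ by $\tilde g$, which is $O(r^2)$ on level $l-r$, and apply \eqref{eq:TV}. This gives
\[
\big|E[g(\x+e)-g(\x)\mid\mathcal H]\big|\le Cr^3/\sqrt h+\text{negligible},
\]
which tends to zero. So the conditional variance of $\tilde g(\x+e)-\tilde g(\x)$ given $\mathcal H$ has mean at least $c$. By the Efron--Stein inequality and \eqref{eq:infl}, there is an $i\in(r,2h]$ such that
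\[
EI(l-i,y)^2\ge c/(h^2r).
\]
By stationarity this holds for every $y$.

\emph{Step 2: the walk feels this influence.} Let $j=\lceil C_2\log r\rceil$ and $k=l-i-j$. Put $\x=(l-i,y)$ and $\mu_k=K_{0,k}(0,\cdot)$. Let $I^\circ$ be $I(\x)$ computed after resampling all levels below $k$.

Let $b$ be the quenched probability that the walk from $\x$ reaches level $k-1$, and let $b'$ be the same probability with $\omega(\x,\cdot)$ resampled. Stopping at level $k-1$ or $l$ gives
\[
|I(\x)-I^\circ|\le Chr(b+b')+\text{negligible}.
\]
The variables $I^\circ,b,b'$ are independent of $\F_k$, and $Eb\le Ce^{-cj}$ by Theorem \ref{thm:regen}. For $C_2$ large it follows that
\[
E[\mu_k(y)^2I(\x)^2]\ge\frac{c}{h^2r}\,E\mu_k(y)^2-\text{negligible}.
\]
By ellipticity, the walk from $0$ hits $\x$ before $T_l$ with probability at least $\kappa^j\mu_k(y)$. Also $E\|\mu_k\|^2\ge c/(r\sqrt n)$, by \eqref{eq:loc} and Cauchy--Schwarz. Hence \eqref{eq:infl} yields
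\begin{equation}\label{eq:suminfl}
\sum_{|y|\le rn}E\big(\partial_{(l-i,y)}f_l(0)\big)^2\ge r^{-C}n^{-1/2}.
\end{equation}

\emph{Step 3: from influences to variance.} Suppose $F$ is a sum of functions, each of which depends on at most $m$ of a family of independent variables. Then the Hoeffding decomposition gives $\sum_\x E(\partial_\x F)^2\le2m\Var F$. Up to a negligible error,
\[
f_l(0)=\sum_y\mu_k(y)(\zeta+\tilde g)(k,y).
\]
Given $\F_k$, the right side is such a sum with $m\le Ch^2r$. So \eqref{eq:suminfl} implies
\[
E\big(f_l(0)-f_k(0)\big)^2\ge r^{-C}n^{-1/2}.
\]
As $l$ runs over the multiples of $4h$ in $[n/4,n/2]$, the intervals $[k,l)$ are disjoint. The differences $f_l(0)-f_k(0)$ are then orthogonal increments of the Doob martingale of $E^0_\omega Y_n$. There are at least $cn/h$ of them, which proves \eqref{eq:lower}. \qed

\end{document}
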